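\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\NP}{\textsf{NP}}
\newcommand{\PP}{\textsf{P}}
\newcommand{\Hom}{\textsc{Hom}}
\newcommand{\LIHom}{\textsc{LIHom}}
\newcommand{\LBHom}{\textsc{LBHom}}
\newcommand{\LSHom}{\textsc{LSHom}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\Nat}{\mathbb{N}}

\title{Homomorphisms from Cubic Graphs and Locally Checkable Partitions Have the Full Power of NP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a fixed host graph $H$, the problems $H$-\Hom{} and $H$-\LIHom{} ask whether a guest graph has a homomorphism, or a locally injective homomorphism, to $H$. Their complexity on guest graphs of bounded degree has been studied for decades without a classification. We prove that there is no \PP{} versus \NP-complete dichotomy, unless $\PP=\NP$. For every language $L\in\NP$ and every $\Delta\geq 3$, we construct a connected graph $H$ for which both problems, restricted to guest graphs of maximum degree at most $\Delta$, are polynomial-time equivalent to $L$. In particular, the Hell--Ne\v{s}et\v{r}il dichotomy has no analogue for cubic graphs. The proof uses a tiling framework in which every input that is not a perfect grid has a solution. With the same framework we show that two further families contain an equivalent of every problem in \NP: the locally checkable vertex partitioning problems of Telle and Proskurowski, with no restriction on the input, and finite-domain constraint satisfaction problems with at most two occurrences per variable. If $\PP\neq\NP$, then tractability is undecidable for each of these families.
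\end{abstract}

\section{Introduction}\label{s-intro}

A \emph{homomorphism} from a \emph{guest graph} $G$ to a \emph{host graph} $H$ is a map $V(G)\to V(H)$ that sends edges to edges. We write $G\to H$ if there is one, and $H$-\Hom{} for the problem of deciding this when $H$ is fixed. Hell and Ne\v{s}et\v{r}il~\cite{HN90} showed that, for a simple graph $H$, this problem is in \PP{} if $H$ is bipartite and is \NP-complete otherwise. Bulatov~\cite{Bu17} and Zhuk~\cite{Zh20} proved that every constraint satisfaction problem (CSP) over a finite domain is in \PP{} or \NP-complete, as conjectured by Feder and Vardi~\cite{FV98}. These theorems are the model for most work on variants of graph homomorphisms.

\medskip\noindent
{\bf Locally constrained homomorphisms.}
A homomorphism $f$ is \emph{locally injective}, \emph{locally bijective} or \emph{locally surjective} if, for every vertex $v$, the induced map $N_G(v)\to N_H(f(v))$ has the property in question. This gives the problems $H$-\LIHom{}, $H$-\LBHom{} and $H$-\LSHom{}. Dichotomies are known for $H$-\LSHom{}~\cite{FP05} and for the list version of $H$-\LIHom{}~\cite{FK06}. See~\cite{FK08,BFJK25} for the many partial results on $H$-\LIHom{} and $H$-\LBHom{}.

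All of these problems belong to the family of \emph{locally checkable vertex partitioning} (LCVP) problems of Telle and Proskurowski~\cite{TP97,BTV13}. Such a problem is given by a $q\times q$ matrix $D$ whose entries are finite or cofinite subsets of $\Nat=\{0,1,\ldots\}$. It asks for a \emph{$D$-partition} of the input graph: a colouring of the vertices with $1,\ldots,q$, not necessarily using all colours, in which the number of neighbours of colour $j$ of every vertex of colour $i$ lies in $D[i,j]$. For instance, $H$-\LIHom{} has the entry $\{0,1\}$ at the edges of $H$ and $\{0\}$ elsewhere.

\medskip\noindent
{\bf Restricting the guest graph.}
Bulteau, Dabrowski, K\"ohler, Ordyniak and Paulusma~\cite{BDKOP22} studied how parameters of the guest graph affect the three locally constrained problems. When the host graph is fixed, the LCVP algorithms deal with the width parameters on their list, but not with the maximum degree. All three problems are \NP-complete for cubic guest graphs and $H=K_4$ (see~\cite{BDKOP22}), which leaves the question of what happens for other hosts.

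For $H$-\Hom{} this question has a long history. By Brooks' theorem, $K_3$-\Hom{} is easy on graphs of maximum degree~$3$. H\"aggkvist and Hell~\cite{HH93} found triangle-free hosts with similar behaviour. Galluccio, Hell and Ne\v{s}et\v{r}il~\cite{GHN00} began a systematic study and obtained both polynomial and \NP-complete cases; see also~\cite{DMN02,MH12}. Siggers~\cite{Si09} proved that for every non-bipartite $H$ the problem is \NP-complete once the degree bound is large enough \emph{in terms of $H$}. To our knowledge, the classification has remained open for every fixed degree bound $\Delta\geq3$. Guzm\'an-Pro and Martin~\cite{GM25} recently asked, in the setting of digraphs, whether a dichotomy survives the exclusion of a fixed subgraph. For undirected graphs, a degree bound is the exclusion of a star. The corresponding restriction for CSPs bounds the number of occurrences of each variable. The case of two occurrences has been studied mainly over the Boolean domain~\cite{Fe01,KKR19}.

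\medskip\noindent
{\bf Our Focus.} We consider the question that underlies these lines of work.

\medskip\noindent
{\it Can the complexity of homomorphism problems be classified when the guest graph has bounded degree, and can the complexity of LCVP problems be classified?}

\medskip\noindent
{\bf Our Results.}
Both answers are negative, because every problem in \NP{} occurs. We call a problem $\Pi$ \emph{equivalent} to a language $L$ if the following two conditions hold.
\begin{itemize}
\item There is a polynomial-time many-one reduction from $L$ to $\Pi$.
\item There is a polynomial-time algorithm that, given an instance of $\Pi$, either correctly rejects it or outputs a possibly empty list of words such that the instance is a yes-instance if and only if all these words are in $L$.
\end{itemize}
The list is there because a disjoint union of instances expresses a conjunction. Equivalence in this sense implies polynomial-time Turing equivalence.

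\begin{theorem}\label{t-hom}
For every $L\in\NP$ and every $\Delta\geq 3$ there is a connected graph $H$ such that $H$-\Hom{} and $H$-\LIHom{}, restricted to guest graphs of maximum degree at most $\Delta$, have the same yes-instances and are equivalent to $L$. This remains true for connected $\Delta$-regular guest graphs.
\end{theorem}

The condition $\Delta\geq3$ is best possible: graphs of maximum degree at most $2$ have treewidth at most $2$, so for them both problems are in \PP{} for every $H$. The next theorem places no restriction on the input.

\begin{theorem}\label{t-lcvp}
Every $L\in\NP$ is equivalent to an LCVP problem.
\end{theorem}

\begin{theorem}\label{t-csp}
For every $L\in\NP$ there is a finite set $\Gamma$ of relations on a finite domain such that $\mathrm{CSP}(\Gamma)$, restricted to instances in which every variable occurs at most twice, is equivalent to $L$.
\end{theorem}

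So, for example, \textsc{Graph Isomorphism} is equivalent to $H$-\Hom{} on cubic graphs for some fixed graph $H$. The three theorems are unconditional. They have the following consequence.

\begin{corollary}\label{c-main}
Assume that $\PP\neq\NP$, and consider the family of problems in Theorem~\ref{t-hom} (for any fixed $\Delta\geq3$), in Theorem~\ref{t-lcvp} or in Theorem~\ref{t-csp}. The family contains a problem that is neither in \PP{} nor \NP-complete. Moreover, given $H$, $D$ or $\Gamma$, it is undecidable whether the corresponding problem is in \PP, and it is undecidable whether it is \NP-complete.
\end{corollary}

Table~\ref{table} puts these results next to the known dichotomies.

\begin{table}[ht]
\centering
\begin{tabular}{lll}
\toprule
problems & inputs & complexity\\
\midrule
$H$-\Hom & all & dichotomy~\cite{HN90}\\
$H$-\LSHom & all & dichotomy~\cite{FP05}\\
$\mathrm{CSP}(\Gamma)$ & all & dichotomy~\cite{Bu17,Zh20}\\
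$H$-\Hom & degree bound large in terms of $H$ & dichotomy~\cite{Si09}\\
$H$-\Hom, $H$-\LIHom & maximum degree at most $2$ & always in \PP\\
$H$-\Hom, $H$-\LIHom & any fixed degree bound $\Delta\geq 3$ & {\bf all of \NP} (Theorem~\ref{t-hom})\\
LCVP & all & {\bf all of \NP} (Theorem~\ref{t-lcvp})\\
$\mathrm{CSP}(\Gamma)$ & at most two occurrences per variable & {\bf all of \NP} (Theorem~\ref{t-csp})\\
\bottomrule
\end{tabular}
\caption{Known and new results. The entries in bold are proved in this paper.}\label{table}
\end{table}

\medskip\noindent
{\bf Techniques.}
Families with the full power of \NP{} were found by Feder and Vardi~\cite{FV98} and by Kun and Ne\v{s}et\v{r}il~\cite{KN08,KN25}. The closest earlier result is that colouring problems with finitely many forbidden coloured subgraphs have this power~\cite{KN25}. Those problems can inspect cycles and reject malformed inputs. Our problems cannot simply reject every input that fails to encode a computation. Indeed, their yes-instances are closed under taking covers, and a cover can unwind every short cycle.

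We therefore \emph{accept} the malformed inputs. Local constraints cannot verify that two walks end at the same vertex, but they can verify that two walks end at different vertices, by giving the ends different colours. In Section~\ref{s-frame} we use this to build a tiling system that has a solution on every connected input except a perfect grid. On a perfect grid, the only way to obtain a solution is to simulate a Turing machine. The idea of following pointers to a local error comes from distributed computing (see, for example,~\cite{BBOS20}). The simulation of machines by tiles is classical~\cite{vEB97}.

For this to work, each cell of the input must have at most one neighbour in each direction. A homomorphism problem cannot ask for this, since duplicating a vertex never changes the answer. Here the degree bound is essential. In Section~\ref{s-hom} we represent cells by almost regular graphs that have no room for duplicated vertices. We then obtain the host graph from a variant of the construction of H\"aggkvist and Hell~\cite{HH93}. An LCVP problem has no degree bound to rely on, and in Section~\ref{s-appl} we turn a duplicated neighbour into one more certifiable error.

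\section{Preliminaries}\label{s-pre}

All graphs are finite, simple and undirected. We often use the fact that a closed walk of odd length $m$ contains an odd cycle of length at most $m$.

\subsection{Turing Machines}\label{ss-tm}

We use nondeterministic machines with one tape, whose positions are $0,1,2,\ldots$. The input $x\in\{0,1\}^*$ is written from position $0$ and is followed by blanks $\square$. The head starts at position $0$ in state $q_0$ and moves left or right in each step. The accepting state $q_{\rm acc}$ has no transitions.

Every $L\subseteq\{0,1\}^*$ in \NP{} is accepted by such a machine $M$ with the following property:
\begin{quote}
all computations on input $x$ halt after the same number $t(x)\geq1$ of steps and visit the same positions $0,\ldots,s(x)$, where $s(x)\geq|x|$ and $t(x)$ is polynomially bounded in $|x|$.
\end{quote}
This is the usual oblivious simulation~\cite{AB09}. The machine deterministically marks off a sufficiently long segment of tape and guesses a certificate in one sweep. It then simulates a verifier for a number of full sweeps that depends only on $|x|$. We can compute $M$ from a verifier for $L$ and a polynomial time bound. We can compute $s(x)$ and $t(x)$ in polynomial time by running any one computation.

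\subsection{Forbidden Patterns}

Let $\Lambda$ be a finite set. A \emph{labelled graph} is a graph with a map from its vertices to $\Lambda$, and homomorphisms of labelled graphs must preserve labels. For a set $\FF$ of labelled graphs, a labelled graph is \emph{$\FF$-free} if no member of $\FF$ has a homomorphism to it.

The next lemma is due to H\"aggkvist and Hell~\cite{HH93} in the unlabelled case; see~\cite{DMN02,DM06} for extensions, including labels. We give a proof because we also need local injectivity.

\begin{lemma}\label{l-universal}
Given $\Delta\geq 2$ and a finite set $\FF$ of connected labelled graphs, one can compute an $\FF$-free labelled graph $H_0$ to which every $\FF$-free labelled graph of maximum degree at most $\Delta$ has a locally injective homomorphism.
\end{lemma}

\begin{proof}
Choose $r\geq2$ such that every member of $\FF$ has at most $r$ vertices, and let $m=\Delta^{2r+1}$. For a labelled graph $X$, let $X[x,i]$ be the labelled subgraph induced by the vertices at distance at most $i$ from $x$.

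The vertices of $H_0$ are the pairs $(x,X)$, where $X$ is an $\FF$-free labelled graph with $x\in V(X)\subseteq\{1,\ldots,m\}$. The pair has the label of $x$. Two pairs $(x,X)$ and $(y,Y)$ are adjacent if $xy$ is an edge of both $X$ and $Y$, and
\[X[x,r-1]=Y[x,r-1],\qquad X[y,r-1]=Y[y,r-1].\]

Let $G$ be $\FF$-free with maximum degree at most $\Delta$. Greedily choose $c\colon V(G)\to\{1,\ldots,m\}$ so that distinct vertices at distance at most $2r$ get distinct values. Let $X_v$ be the copy of $G[v,r]$ obtained by renaming the vertices by $c$. If $uv$ is an edge, then $G[u,r-1]$ is the ball of radius $r-1$ around $u$ in both $G[u,r]$ and $G[v,r]$. Hence $v\mapsto(c(v),X_v)$ is a homomorphism to $H_0$. It is locally injective by the choice of $c$.

Now suppose that $v\mapsto(x_v,X_v)$ is a homomorphism from some $F\in\FF$ to $H_0$. Fix $o\in V(F)$ and put $X=X_o$. We claim that
\[X[x_v,r-i]=X_v[x_v,r-i]\]
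for every $v$ at distance $i$ from $o$; note that $i\leq r-1$. This is clear for $i=0$. Let it hold for $u$ at distance $i$, and let $v$ be a neighbour of $u$ at distance $i+1$. Then $x_v$ is adjacent to $x_u$ in both $X_u$ and $X$. In each of these graphs, the ball of radius $r-i-1$ around $x_v$ lies inside the common ball of radius $r-i$ around $x_u$. Thus $X[x_v,r-i-1]=X_u[x_v,r-i-1]$, and this equals $X_v[x_v,r-i-1]$ by the definition of adjacency. This proves the claim.

As $r-i\geq1$, the claim shows that $v\mapsto x_v$ is a homomorphism from $F$ to $X$. This is impossible because $X$ is $\FF$-free.
\end{proof}

\section{Our Tiling Framework}\label{s-frame}

In this section we define a tiling problem on graphs that are meant to be grids but need not be. All our later results are reductions to and from this problem.

\subsection{Boards and Rectangles}

There are four \emph{sides}: east, north, west and south. A \emph{type} consists of two coordinates $(i,j)\in\mathbb Z_3^2$, a set of \emph{open} sides and a letter from $\{0,1,\square\}$. The other sides are \emph{closed}. We number the types $1,\ldots,k$. Let $\sigma$ be a type with coordinates $(i,j)$.
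\begin{itemize}
\item A type $\tau$ \emph{fits east of} $\sigma$, and $\sigma$ \emph{fits west of} $\tau$, if all of the following hold: $\tau$ has coordinates $(i+1,j)$; the east side of $\sigma$ and the west side of $\tau$ are open; $\sigma$ and $\tau$ agree on whether north is open and on whether south is open; and if $\sigma$ has letter $\square$, then so does $\tau$.
\item A type $\tau$ \emph{fits north of} $\sigma$, and $\sigma$ \emph{fits south of} $\tau$, if all of the following hold: $\tau$ has coordinates $(i,j+1)$; the north side of $\sigma$ and the south side of $\tau$ are open; and $\sigma$ and $\tau$ agree on whether east is open and on whether west is open.
\end{itemize}
Because of the coordinates, $\tau$ fits on at most one side of $\sigma$, and no type fits on any side of itself. We say that two types \emph{fit} if one fits on some side of the other.

A \emph{board} is a graph whose vertices, called \emph{cells}, have types, such that the types of adjacent cells fit and every cell has at most one neighbour on each side. We write $e(v)$ and $n(v)$ for the east and north neighbours of $v$, if they exist. The partial maps $e$ and $n$ are injective. A cell is an \emph{origin} if its west and south sides are closed.

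A board is a \emph{rectangle} if its cells can be named $v_{i,j}$, for $0\leq i\leq a$ and $0\leq j\leq b$, so that its edges are given exactly by $e(v_{i,j})=v_{i+1,j}$ and $n(v_{i,j})=v_{i,j+1}$, and every cell has a neighbour on each of its open sides. The letters of $v_{0,0},\ldots,v_{a,0}$ then spell a word $x\in\{0,1\}^*$ followed by zero or more blanks. We call $x$ the \emph{word} of the rectangle. Rectangles can be recognised in polynomial time.

A cell $v$ is \emph{faulty} if
\begin{itemize}
\item its east or north side is open but has no neighbour, or
\item $n(e(v))$ and $e(n(v))$ both exist and are different.
\end{itemize}
A cell is \emph{reachable} from $v$ if it is obtained from $v$ by zero or more applications of $e$ and $n$.

\begin{lemma}\label{l-rect}
Let $o$ be an origin of a connected board $B$. If no faulty cell is reachable from $o$, then $B$ is a rectangle.
\end{lemma}

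\begin{proof}
The sequence $o,e(o),e(e(o)),\ldots$ has no repetition, since $e$ is injective and $o$ has no west neighbour. Call its cells $v_{0,0},\ldots,v_{a,0}$. The last one is not faulty, so its east side is closed. In the same way, $n$ gives a sequence $o=v_{0,0},\ldots,v_{0,b}$ whose last cell has a closed north side.

Suppose that $j<b$ and that we have reachable cells $v_{0,j},\ldots,v_{a,j}$ with $e(v_{i,j})=v_{i+1,j}$ for $i<a$. The north side of $v_{0,j}$ is open, so the same holds for all these cells. Hence $v_{i,j+1}=n(v_{i,j})$ exists for all $i$. For $i<a$, the east side of $v_{i,j+1}$ is open, as that of $v_{i,j}$ is. So $e(v_{i,j+1})$ exists, and it equals $v_{i+1,j+1}$ because $v_{i,j}$ is not faulty.

This defines $v_{i,j}$ for all $i\leq a$ and $j\leq b$. By the rules for fitting, the west sides in column $0$, the east sides in column $a$, the south sides in row $0$ and the north sides in row $b$ are closed. The cells $v_{i,j}$ are distinct, since from $v_{i,j}$ one can make exactly $i$ steps west and exactly $j$ steps south. Every open side of these cells is occupied by another one of them, so they have no further neighbours. As $B$ is connected, it has no further cells.
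\end{proof}

\subsection{The Tiles}

A \emph{tiling system} consists of a finite set $\Lambda$ of \emph{tiles}, a set $\Lambda_\sigma\subseteq\Lambda$ of \emph{allowed} tiles for each type $\sigma$, and two binary relations on $\Lambda$, the \emph{east rule} and the \emph{north rule}. A \emph{tiling} of a board gives each cell an allowed tile so that the tiles of $v$ and $e(v)$ obey the east rule, and the tiles of $v$ and $n(v)$ obey the north rule, whenever these cells exist. An open side without a neighbour imposes no condition.

Fix $L\in\NP$ and a machine $M$ for $L$ as in Section~\ref{ss-tm}. Our system has two kinds of tiles, and both rules require adjacent tiles to be of the same kind.

\medskip\noindent
{\bf Error tiles.}
An error tile has a \emph{mode}, which is one of \textsf{idle}, \textsf{east}, \textsf{north} and \textsf{claim}, and five entries $c,c_e,c_n,c_{en},c_{ne}\in\{0,1,2\}$. We think of $c$ as the shade of the cell. The other entries record the shades of the cells reached by the indicated steps, read from left to right. The tile is allowed for a type if the following hold:
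\begin{itemize}
\item in mode \textsf{east} the east side is open, and in mode \textsf{north} the north side is open;
\item in mode \textsf{claim} both these sides are open and $c_{en}\neq c_{ne}$;
\item in mode \textsf{idle} the type is not that of an origin.
\end{itemize}
For $w=e(v)$, the east rule requires that $c_e(v)=c(w)$, that $c_{en}(v)=c_n(w)$, and that $w$ is not \textsf{idle} if $v$ has mode \textsf{east}. For $w=n(v)$, the north rule requires that $c_n(v)=c(w)$, that $c_{ne}(v)=c_e(w)$, and that $w$ is not \textsf{idle} if $v$ has mode \textsf{north}.

\begin{lemma}\label{l-error}
A connected board has a tiling by error tiles if and only if it is not a rectangle.
\end{lemma}

\begin{proof}
Suppose that a rectangle has such a tiling. Start at its origin, which is not \textsf{idle}, and move as the modes \textsf{east} and \textsf{north} direct. We never leave the rectangle or meet an \textsf{idle} cell, so we arrive at a cell $v$ with mode \textsf{claim}. The cells $n(e(v))$ and $e(n(v))$ exist and coincide. By the two rules, both $c_{en}(v)$ and $c_{ne}(v)$ equal the shade of this cell, a contradiction.

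Now let $B$ be a connected board that is not a rectangle. Form an auxiliary graph on the cells by joining $n(e(v))$ to $e(n(v))$ whenever they exist and are different. Since $e$ and $n$ are injective, this graph has maximum degree at most $2$. Let $c$ be a proper $3$-colouring of it. Let the other four entries record the shades of the corresponding cells, with value $0$ if the cell does not exist.

If a cell has an open east or north side without a neighbour, choose such a side as its mode. Give every other faulty cell mode \textsf{claim}, which is allowed by the choice of $c$. If a cell is not faulty but some faulty cell is reachable from it, let its mode be the first step of a shortest route to a faulty cell. Make all remaining cells \textsf{idle}. Both rules hold, and by Lemma~\ref{l-rect} no origin is \textsf{idle}.
\end{proof}

\noindent
{\bf Computation tiles.}
A computation tile has a colour on each side, which we list in the order south, north, west, east. Let $\gamma$ range over the tape symbols of $M$ and $q$ over its states. The tiles are:
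\begin{itemize}
\item $(\gamma,\gamma,-,-)$ and $((q_{\rm acc},\gamma),\gamma,-,-)$;
\item $((q,\gamma),\gamma',-,(q',\rightarrow))$ for each transition from $(q,\gamma)$ that writes $\gamma'$, enters $q'$ and moves right, and $((q,\gamma),\gamma',(q',\leftarrow),-)$ for each such transition that moves left;
\item $(\gamma,(q,\gamma),(q,\rightarrow),-)$ and $(\gamma,(q,\gamma),-,(q,\leftarrow))$.
\end{itemize}
The rules require adjacent tiles to have the same colour on their common side. A tile is allowed for a type with letter $\gamma$ if the following hold:
\begin{itemize}
\item a closed east or west side has colour $-$;
\item the colour of a closed north side is a tape symbol;
\item a closed south side has colour $(q_0,\gamma)$ if the type is that of an origin, and $\gamma$ otherwise.
\end{itemize}

\begin{lemma}\label{l-comp}
A rectangle with columns $0,\ldots,a$, rows $0,\ldots,b$ and word $x$ has a tiling by computation tiles if and only if $x\in L$, $a\geq s(x)$ and $b\geq t(x)$.
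\end{lemma}

\begin{proof}
The south colours of row $0$ must spell positions $0,\ldots,a$ of the initial configuration on input $x$. A tile that receives a head must be next to a transition tile that sends it. So if the south colours of a row spell a non-accepting configuration, the tilings of that row correspond to the steps of $M$ that stay within positions $0,\ldots,a$, and the north colours spell the next configuration. If the configuration is accepting, the head is erased, and all later rows copy the tape. The north colours of row $b$ must not contain a head. Hence a tiling exists exactly when $M$ has an accepting computation on $x$ that has at most $b$ steps and stays within positions $0,\ldots,a$. Every computation on $x$ has $t(x)$ steps and visits exactly the positions $0,\ldots,s(x)$, so the lemma follows.
\end{proof}

We summarise the framework as follows.

\begin{theorem}\label{t-board}
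For every $L\in\NP$ there is a tiling system with the following properties.
\begin{enumerate}
\item[(i)] Every connected board that is not a rectangle has a tiling.
\item[(ii)] From a word $x$ one can compute in polynomial time a rectangle $R_x$, with at least two cells, that has a tiling if and only if $x\in L$.
\item[(iii)] The problem of deciding whether a board has a tiling is equivalent to $L$.
\end{enumerate}
\end{theorem}

\begin{proof}
Lemma~\ref{l-error} gives (i). It also shows that a rectangle can only be tiled by computation tiles, so Lemma~\ref{l-comp} decides whether it has a tiling. For (ii), take $a=s(x)$ and $b=t(x)$, give $v_{i,j}$ the coordinates $(i,j)$ modulo $3$, write $x$ at the start of row $0$ and use the letter $\square$ elsewhere. For (iii), it remains to reduce a given board to $L$. Discard the components that are not rectangles. Reject if some rectangle violates $a\geq s(x)$ or $b\geq t(x)$ for its word $x$. Otherwise, output the words of all the rectangles.
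\end{proof}

For the rest of the paper we fix $L$ and this tiling system.

\section{Guest Graphs of Bounded Degree}\label{s-hom}

In this section we prove Theorem~\ref{t-hom}. Fix $\Delta\geq3$. We first construct a gadget for each type. We then show how to read a board from an arbitrary guest graph of maximum degree at most $\Delta$.

\subsection{The Gadgets}

Recall that $k$ is the number of types. Let
\[h=16k+1,\qquad p=(\Delta-1)h+2 .\]
Let $A$ be the graph on $\{0,\ldots,p-1\}$ in which $x<y$ are adjacent if $y-x\equiv1\pmod h$. Equivalently, $A$ is the circulant graph on $\mathbb Z_p$ with the steps $1+\ell h$ for $0\leq\ell\leq\Delta-1$. This set of steps is closed under negation and contains $+1$ and $-1$. So $A$ is $\Delta$-regular. It is known as a generalised Andr\'asfai graph.

For a type $\sigma\in\{1,\ldots,k\}$, put $d=d_\sigma=4k+4\sigma$, so that $4k+4\leq d\leq8k$. The \emph{gadget} $K_\sigma$ is obtained from $A$ by deleting the two edges $\{0,h+1\}$ and $\{d,d+h+1\}$. The vertices $0$ and $h+1$ are its \emph{horizontal ports}, and $d$ and $d+h+1$ are its \emph{vertical ports}. The four ports have degree $\Delta-1$, and all other vertices have degree $\Delta$. All gadgets are connected and have the same numbers of vertices and edges.

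\begin{lemma}\label{l-gadget}
The gadgets have the following properties.
\begin{enumerate}
\item[(a)] $K_\sigma$ has no odd cycle of length at most $h$.
\item[(b)] Any two distinct vertices of $K_\sigma$ are joined by a walk of length $h$. Every edge lies on a closed walk of length $h+2$.
\item[(c)] Each horizontal port is at distance at least $4k+3$ from each vertical port. No two ports are adjacent.
\item[(d)] The non-port vertices can be partitioned into two sets $Q_1$ and $Q_2$, each of which induces a connected subgraph and contains a neighbour of every port.
\item[(e)] Every homomorphism from a gadget to a graph with no odd cycle of length at most $h$ is injective. Every homomorphism $K_\sigma\to K_\tau$ is an isomorphism, and if there is one, then $\sigma=\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Regard the vertices as integers. An increasing step adds $1$ modulo $h$, and a decreasing step subtracts $1$. Consider a closed walk with $u$ increasing and $u'$ decreasing steps. Then $u,u'\geq1$ and $u\equiv u'\pmod h$. If $u+u'$ is odd, then $|u-u'|\geq h$, and so $u+u'\geq h+2$.

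(b) Let $x\neq y$. Since $h$ is odd, it is invertible modulo $p$. So $y-x\equiv h(1+T)\pmod p$ for some $T$ with $0\leq T\leq p-2=(\Delta-1)h$. Write $T=(\Delta-1)j+\ell$ with $0\leq j\leq h-1$ and $0\leq\ell\leq\Delta-1$. Take $j$ steps $-1\equiv1+(\Delta-1)h$, take $h-1-j$ steps $+1$, and take one special step $1+\ell h$. These $h$ steps add up to $h+hT$, so in any order they lead from $x$ to $y$ in $A$. By choosing the order, we can start the special step at any of the $h$ vertices $x-j,\ldots,x+h-1-j$. At most four of these are ports, and no edge with step $\pm1$ was deleted. Hence some order gives a walk in $K_\sigma$. For the second statement, extend the edge to a path of length $2$ and join its ends by a walk of length $h$.

(c) The residues modulo $h$ of adjacent vertices differ by $\pm1$. The horizontal ports have residues $0$ and $1$, and the vertical ports have residues $d$ and $d+1$. So their distance is at least $\min\{d-1,h-d-1\}=d-1\geq4k+3$. The edges between the two horizontal ports and between the two vertical ports were deleted.

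(d) In terms of open intervals of integers, let
\[Q_1=(0,d)\cup(h+1,d+h+1),\qquad Q_2=(d,h+1)\cup(d+h+1,p).\]
Each interval spans a path. The edge $\{1,h+2\}$ joins the two intervals of $Q_1$, and the edge $\{d+1,d+h+2\}$ joins those of $Q_2$. For each port $x$, one of $x-1$ and $x+1$ (modulo $p$) lies in $Q_1$ and the other in $Q_2$.

(e) By (b), identifying two vertices creates a closed walk of the odd length $h$. This proves the first statement. With (a), it shows that a homomorphism $K_\sigma\to K_\tau$ is injective, and so it is an isomorphism by counting vertices and edges.

An isomorphism maps ports to ports, so it preserves the largest distance between two ports. In $K_\sigma$ this distance is at least $d$, by the residues of $0$ and $d$. The two horizontal ports are joined by the path $0,1,h+2,h+1$, and the two vertical ports by a similar path of length $3$. Each horizontal port is joined to a vertical port by $d$ steps $+1$. So the largest distance lies in $[d_\sigma,d_\sigma+3]$. These intervals are disjoint for different types.
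\end{proof}

A \emph{copy} of type $\sigma$ in a graph is a subgraph isomorphic to $K_\sigma$. Its \emph{ports} are the vertices that have degree $\Delta-1$ within the copy. The next lemma is the reason for making the gadgets almost regular.

\begin{lemma}\label{l-overlap}
Let $G$ be a connected graph with maximum degree at most $\Delta$ and at least $2p$ vertices. If $K$ and $K'$ are distinct copies in $G$ with a common vertex, then $K\cup K'$ has no homomorphism to a gadget.
\end{lemma}

\begin{proof}
Suppose that $f\colon K\cup K'\to K_\tau$ is a homomorphism. By Lemma~\ref{l-gadget}(e), it maps each of $K$ and $K'$ isomorphically onto $K_\tau$. Call a vertex of $K_\tau$ \emph{shared} if its preimages in $K$ and in $K'$ coincide. The shared vertices are exactly the images of the vertices in $V(K)\cap V(K')$, so there is at least one.

If a non-port vertex is shared, then its preimage has $\Delta$ neighbours in $K$ and $\Delta$ neighbours in $K'$. These must be the same vertices, so all its neighbours in $K_\tau$ are shared. If a port is shared, then it has a shared neighbour because $2(\Delta-1)>\Delta$, and this neighbour is not a port. Hence some non-port vertex is shared. By Lemma~\ref{l-gadget}(d), one of $Q_1$ and $Q_2$ is entirely shared, and so are all four ports.

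If the other set contained a shared vertex, then every vertex would be shared and we would have $K=K'$. So it contains none. Then every port of $K$ is also a port of $K'$ and has a neighbour in $V(K')\setminus V(K)$. Thus all vertices of $K\cup K'$ have degree $\Delta$ in $K\cup K'$. As $G$ is connected, $G=K\cup K'$. But this graph has fewer than $2p$ vertices, a contradiction.
\end{proof}

\subsection{Encoding Rectangles}

The \emph{encoding} $\widehat R$ of a rectangle $R$ has a \emph{block} for each cell, which is a copy of the gadget of its type. The blocks are disjoint. For each pair $v,e(v)$ we join a horizontal port of the block of $v$ to a horizontal port of the block of $e(v)$. For each pair $v,n(v)$ we do the same with vertical ports. We use each port at most once and call the new edges \emph{links}. The graph $\widehat R$ is connected and has maximum degree $\Delta$.

\begin{lemma}\label{l-rigid}
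The graph $\widehat R$ has no odd cycle of length at most $h$. Every homomorphism $K_\sigma\to\widehat R$ is an isomorphism onto a block of type $\sigma$.
\end{lemma}

\begin{proof}
Consider a cycle that is not contained in a block. Its links form a closed trail in the grid $R$. This trail never reverses, so it has steps in all four directions and turns at least four times. At each turn, the cycle passes through a block between a horizontal and a vertical port. By Lemma~\ref{l-gadget}(c), its length is at least $4(4k+3)+4>h+2$. Together with Lemma~\ref{l-gadget}(a), this proves the first statement.

It also follows that every closed walk of length $h+2$ is a cycle inside a block. By Lemma~\ref{l-gadget}(b), a homomorphism $K_\sigma\to\widehat R$ therefore maps no edge to a link. As $K_\sigma$ is connected, its image lies in one block, and Lemma~\ref{l-gadget}(e) applies.
\end{proof}

\subsection{The Host Graph}

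We use the set $\Lambda$ of tiles as our set of labels. Let $\FF$ consist of the following connected labelled graphs. In (F1)--(F5) we take all possible labellings.
\begin{description}
\item[(F1)] An odd cycle of length at most $h$.
\item[(F2)] A union of two copies with a common vertex, if this union has no homomorphism to a gadget.
\item[(F3)] A gadget with an additional edge between two of its ports.
\item[(F4)] Two disjoint copies whose types do not fit, with an edge from a port of one to a port of the other.
\item[(F5)] Three disjoint copies of types $\sigma,\tau,\tau'$, where $\tau$ and $\tau'$ fit on the same side of $\sigma$, with two additional edges. These join two distinct ports of the first copy to a port of the second and to a port of the third, respectively.
\item[(F6)] A gadget $K_\sigma$ whose labelling is not constant with a value in $\Lambda_\sigma$.
\item[(F7)] Two disjoint copies of types $\sigma$ and $\tau$, with constant labels $\lambda$ and $\mu$ and an edge from a port of one to a port of the other, where $\tau$ fits east (respectively, north) of $\sigma$ and $(\lambda,\mu)$ violates the east (respectively, north) rule.
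\end{description}
The set $\FF$ is finite. Let $H_0$ be the graph given by Lemma~\ref{l-universal}. We obtain the connected graph $H$ by adding a vertex $z$, with any label, and joining it to one vertex in each component of $H_0$.

\begin{lemma}\label{l-host}
For a graph $G$ of maximum degree at most $\Delta$, the following are equivalent: $G$ has a homomorphism to $H$; $G$ has an $\FF$-free labelling; $G$ has a locally injective homomorphism to $H$.
\end{lemma}

\begin{proof}
The vertex $z$ lies on no cycle. Hence $H$, like $H_0$, has no odd cycle of length at most $h$, and every closed walk of length $h+2$ in $H$ is a cycle that avoids $z$. Every vertex of a graph in (F2)--(F7) lies on a closed walk of length $h+2$. So a homomorphism from such a graph to $H$ would have its image in $H_0$. It follows that $H$ is $\FF$-free.

Consequently, a homomorphism $G\to H$ pulls the labels back to an $\FF$-free labelling of $G$. Such a labelling gives a locally injective homomorphism to $H_0\subseteq H$ by Lemma~\ref{l-universal}. The remaining implication is trivial.
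\end{proof}

Call a graph \emph{clean} if none of the underlying graphs in (F1)--(F5) has a homomorphism to it. A graph that is not clean has no $\FF$-free labelling.

\begin{lemma}\label{l-decode}
Let $G$ be a clean connected graph with maximum degree at most $\Delta$ and at least $2p$ vertices. Let $B(G)$ have one cell for each copy in $G$, with the type of that copy, and let two cells be adjacent if an edge of $G$ joins ports of the two copies. Then $B(G)$ is a board, and $G\to H$ if and only if $B(G)$ has a tiling.
\end{lemma}

\begin{proof}
By (F1) and Lemma~\ref{l-gadget}(e), every homomorphism from a gadget to $G$ is an isomorphism onto a copy, and so it maps ports to ports. By (F2) and Lemma~\ref{l-overlap}, the copies are pairwise disjoint. By (F3), an edge between ports joins two different copies, and by (F4) their types fit. Suppose that a copy has two such edges that lead to the same side. A port has at most one edge outside its copy, so the two edges start at distinct ports. This gives a homomorphism from a graph in (F5), which is impossible. Hence $B(G)$ is a board.

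Suppose that $G$ has an $\FF$-free labelling. By (F6), it is constant on each copy, and its value there is an allowed tile. By (F7), these tiles obey both rules. So $B(G)$ has a tiling.

Conversely, given a tiling, label the vertices of each copy by its tile and label all other vertices arbitrarily. The graphs in (F1)--(F5) have no homomorphism to $G$. A homomorphism from a graph in (F6) or (F7) would exhibit a cell whose tile is not allowed, or two adjacent cells that violate a rule. So the labelling is $\FF$-free. The statement now follows from Lemma~\ref{l-host}.
\end{proof}

\begin{lemma}\label{l-encode}
If $R$ is a rectangle with at least two cells, then $\widehat R\to H$ if and only if $R$ has a tiling.
\end{lemma}

\begin{proof}
We check that $\widehat R$ is clean. Lemma~\ref{l-rigid} excludes (F1) and shows that every homomorphism maps each copy isomorphically onto a block of the same type. Two copies with a common vertex must go to the same block, which excludes (F2). Two ports of one block are never adjacent, so an edge between ports must go to a link. This excludes (F3), and it excludes (F4) because linked blocks have types that fit. Finally, links at distinct ports of a block lead to different sides, which excludes (F5).

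The copies in $\widehat R$ are exactly its blocks, so $B(\widehat R)=R$. As $\widehat R$ has at least $2p$ vertices, Lemma~\ref{l-decode} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-hom}]
By Lemma~\ref{l-host}, the two problems have the same yes-instances of maximum degree at most $\Delta$.

We first reduce them to $L$. We treat each component $G$ of the guest graph separately. If $G$ has fewer than $2p$ vertices, we decide it by brute force. Otherwise we test whether it is clean and reject if it is not. If it is clean, we compute $B(G)$. These steps take polynomial time, since they only involve homomorphisms from finitely many fixed graphs. We then apply Lemma~\ref{l-decode} and Theorem~\ref{t-board}(iii), and we concatenate the resulting lists of words.

In the other direction, $x\in L$ if and only if $\widehat{R_x}\to H$, by Theorem~\ref{t-board}(ii) and Lemma~\ref{l-encode}. To obtain a regular graph, take $\Delta$ disjoint copies of $\widehat{R_x}$. For each unused port $v$, add a complete bipartite graph $K_{\Delta,\Delta-1}$ and join its larger side to the $\Delta$ copies of $v$ by a matching. The resulting graph $G_x$ is $\Delta$-regular. It is connected because there is at least one unused port. It contains $\widehat{R_x}$, and it also has a homomorphism to $\widehat{R_x}$: send the smaller side of the graph added for $v$ to $v$, and the larger side to a neighbour of $v$. Hence $G_x\to H$ if and only if $x\in L$.
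\end{proof}

\section{Further Applications of the Framework}\label{s-appl}

\subsection{Locally Checkable Vertex Partitioning}

An entry of the matrix $D$ counts the neighbours of a single colour. It therefore cannot say that a cell has at most one east neighbour, whose colour may be any of several tiles. Instead, we add colours that can be used only near a cell with two neighbours on the same side, and we exempt them from the tiling rules.

\begin{proof}[Proof of Theorem~\ref{t-lcvp}]
A \emph{fork type} is a triple $\phi=(\sigma_0,\sigma_1,\sigma_2)$ of types such that $\sigma_1$ and $\sigma_2$ fit on the same side of $\sigma_0$. We use the colours \textsf{leaf} and \textsf{marker} and the following \emph{cell colours}, each of which has a type:
\begin{itemize}
\item an \emph{ordinary} colour $(\sigma,\lambda)$ of type $\sigma$, for each $\lambda\in\Lambda_\sigma$;
\item a \emph{fork} colour $(\phi,i)$ of type $\sigma_i$, for each fork type $\phi$ and each $i\in\{0,1,2\}$;
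\item a \emph{satellite} colour $(\sigma,\phi,i)$ of type $\sigma$, whenever the types $\sigma$ and $\sigma_i$ fit.
\end{itemize}
The matrix $D$ expresses the conditions below. All entries that they do not mention are $\Nat$.
\begin{description}
\item[(D1)] A \textsf{leaf} has exactly one \textsf{marker} neighbour and no other neighbour. A \textsf{marker} has exactly two \textsf{leaf} neighbours and no \textsf{marker} neighbour.
\item[(D2)] A vertex with a cell colour of type $\sigma\in\{1,\ldots,k\}$ has exactly $\sigma+1$ \textsf{marker} neighbours and no \textsf{leaf} neighbour. It has no neighbour with a cell colour whose type does not fit $\sigma$.
\item[(D3)] Two ordinary colours whose types fit may be adjacent only if their tiles obey the rule for the corresponding direction.
\item[(D4)] A vertex of colour $(\phi,0)$ has at least one neighbour of colour $(\phi,1)$ and at least one of colour $(\phi,2)$. A vertex of colour $(\phi,1)$ or $(\phi,2)$ has at least one neighbour of colour $(\phi,0)$. A vertex of colour $(\sigma,\phi,i)$ has at least one neighbour of colour $(\phi,i)$.
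\end{description}

Let $G$ be any graph. In a $D$-partition of $G$, the vertices of colour \textsf{leaf} are exactly those of degree $1$, and the vertices of colour \textsf{marker} are exactly their neighbours. The type of every other vertex is determined by its number of \textsf{marker} neighbours. We compute these forced roles and reject if they are inconsistent or violate (D1) or (D2). Otherwise, let $Y$ be the subgraph induced by the remaining vertices, which we call cells. Each cell has a type, and the types of adjacent cells fit. It remains to decide, for each component $C$ of $Y$, whether its cells can be given colours of the right types that satisfy (D3) and (D4).

A \emph{fork} consists of a cell, its \emph{centre}, and two of its neighbours on the same side. First suppose that $C$ has no fork, so $C$ is a board. By (D4), if any colour that is not ordinary is used, then some colour $(\phi,0)$ is used, and a vertex of that colour is the centre of a fork. Hence only ordinary colours can be used, and $C$ can be coloured if and only if it has a tiling.

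Now suppose that $C$ has a fork. We show that $C$ can always be coloured. Choose an inclusion-maximal family of pairwise disjoint forks, and give the three cells of each the corresponding fork colours. By maximality, every uncoloured centre of a fork is adjacent to a cell of a chosen fork. Give it the corresponding satellite colour. Let $W\neq\emptyset$ be the set of cells coloured so far. Condition (D4) holds at all of them.

The graph $C-W$ contains no centre of a fork, so it is a board. Let $B$ be one of its components. As $C$ is connected, some cell $v$ of $B$ has a neighbour in $W$. The side of $v$ on which this neighbour lies is open. Since $v$ is not the centre of a fork, it has no neighbour in $B$ on that side. So $B$ is not a rectangle, and it has a tiling by Theorem~\ref{t-board}(i). We use these tilings to give ordinary colours to $C-W$. Condition (D3) holds, as it does not concern the cells in $W$.

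Thus $G$ has a $D$-partition if and only if the board formed by the fork-free components of $Y$ has a tiling. Theorem~\ref{t-board}(iii) completes the reduction to $L$.

Conversely, given $x$, attach to each cell of $R_x$ of type $\sigma$ exactly $\sigma+1$ new neighbours, each with two new neighbours of degree $1$. For this graph we have $Y=R_x$, so it has a $D$-partition if and only if $x\in L$.
\end{proof}

\subsection{Two Occurrences per Variable}

An instance of $\mathrm{CSP}(\Gamma)$ is a list of constraints, each of which applies a relation from $\Gamma$ to a tuple of variables. The question is whether some assignment satisfies them all. An \emph{occurrence} of a variable is a position in one of these tuples.

\begin{proof}[Proof of Theorem~\ref{t-csp}]
The domain has two kinds of values.
\begin{itemize}
\item There is a \emph{loose} value $(\sigma,\delta)$ for each type $\sigma$ and each of its open sides $\delta$.
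\item There is a \emph{link} value $(\sigma,\lambda,\delta,\tau,\mu)$ whenever $\delta$ is east or north, $\tau$ fits on side $\delta$ of $\sigma$, and the tiles $\lambda\in\Lambda_\sigma$ and $\mu\in\Lambda_\tau$ obey the rule for $\delta$. We say that this value \emph{shows} $(\sigma,\lambda)$ on side $\delta$ and shows $(\tau,\mu)$ on the side opposite to $\delta$.
\end{itemize}
For each type $\sigma$ with at least one open side, $\Gamma$ has a relation $S_\sigma$ with one position for each open side. A tuple belongs to $S_\sigma$ if there is a tile $\lambda\in\Lambda_\sigma$ such that, for every open side $\delta$, the entry at position $\delta$ is either $(\sigma,\delta)$ or a link value that shows $(\sigma,\lambda)$ on side $\delta$.

Consider an instance in which every variable occurs at most twice. Suppose that a variable occurs once, or occurs twice at the same position $\delta$ of the same relation $S_\sigma$. We may give it the loose value $(\sigma,\delta)$, since this never violates a constraint that was satisfied before. Every other variable that occurs must take a link value. This is possible only if its two occurrences are at opposite sides $\delta$ and $\delta'$ of constraints $S_\sigma$ and $S_\tau$, where $\tau$ fits on side $\delta$ of $\sigma$. We reject if this fails for some variable.

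Otherwise, take the constraints as cells and these variables as edges. The result is a board, because each side of a cell has only one position. The tiles that witness the constraints in a satisfying assignment form a tiling of this board. Conversely, a tiling determines a link value for each edge, and these values satisfy all constraints. So Theorem~\ref{t-board}(iii) gives the reduction to $L$. The rectangle $R_x$ arises in this way from the instance with one constraint per cell and one variable per edge, which gives the reduction from $L$.
\end{proof}

\subsection{Intermediate Problems and Undecidability}

\begin{proof}[Proof of Corollary~\ref{c-main}]
Ladner~\cite{La75} proved that if $\PP\neq\NP$, then some $L\in\NP\setminus\PP$ is not \NP-hard, even under polynomial-time Turing reductions. A problem equivalent to $L$ is neither in \PP{} nor \NP-complete.

For a Turing machine $N$, let $L_N$ be the set of words $x$ such that $x$ encodes a satisfiable formula and $N$ halts on the empty input within $|x|$ steps. If $N$ does not halt, then $L_N$ is empty, and every problem equivalent to $L_N$ is in \PP. If $N$ halts, then $L_N$ differs from \textsc{Sat} on finitely many words, and every problem in \NP{} that is equivalent to $L_N$ is \NP-complete. From $N$ we can compute a machine $M$ for $L_N$ as in Section~\ref{ss-tm}. Our constructions of the tiling system and of $H$, $D$ and $\Gamma$ are all computable from $M$ and $\Delta$. Since $\PP\neq\NP$, an algorithm for either question would decide whether $N$ halts.
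\end{proof}

\section{Conclusions}\label{s-con}

We showed that $H$-\Hom{} and $H$-\LIHom{} on guest graphs of maximum degree at most $\Delta$ change from being always tractable to representing all of \NP{} between $\Delta=2$ and $\Delta=3$. Unless $\PP=\NP$, this rules out both a dichotomy and a decidable tractability criterion. The same holds for LCVP problems and for CSPs with two occurrences per variable. A dichotomy for locally constrained homomorphisms must therefore use more than the fact that their constraints count colours in neighbourhoods.

Our results say nothing about $H$-\LIHom{} on unrestricted guest graphs, or about $H$-\LBHom{} and $H$-\LSHom{}. Error tilings leave most tiles unused, whereas a locally surjective homomorphism to a connected host uses every host vertex. Does $H$-\LSHom{} have a dichotomy on guest graphs of maximum degree at most $\Delta$, for each fixed $\Delta\geq3$? Our host graphs are also very large, and their maximum degree depends on $L$. Is there a dichotomy for $H$-\Hom{} when both the guest and the host graph have maximum degree~$3$?

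\end{document}
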